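\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

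\begin{document}
\title{A characterization of the Liouville quantum gravity measure\\ by reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We study random measures on $\R^d$, taken modulo multiplicative constants, that are ergodic, invariant under similarities and reflection positive. We assume no underlying field, no Gaussianity and no independence between scales. If the normalized mass has moments of all orders below one, we prove that in $d=2$ the measure is the Liouville quantum gravity measure for some $\gamma\in[0,2]$, and that in $d\geq3$ it is the Lebesgue measure. The order one cannot be lowered, even for measures without atoms. Assuming only logarithmic moments, we reconstruct from every such planar measure a multiple of the Gaussian free field. We also find all possible values of the mean scaling exponent and the intermittency parameter, and show that the Liouville measures are the only extremal measures up to and including criticality.

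\tableofcontents

\section{Introduction and main results}

A multiplicative chaos is a random measure of the form ``$e^{X(x)}\dd x$'', where $X$ is a log-correlated random distribution. The first example was the lognormal model of Kolmogorov and Obukhov for turbulent dissipation \cite{Ko62}, which Kahane turned into the theory of Gaussian multiplicative chaos (GMC) \cite{Ka85}. In the plane, the choice $X=\gamma h$ with $h$ the Gaussian free field (GFF) gives the area measure of Liouville quantum gravity (LQG) \cite{DS11,BP24}. In these constructions Gaussianity is an input. Symmetry does not explain it, since there are log-Poisson and other infinitely divisible cascades with the same scaling properties \cite{BaMa02,BM03,RV14}. We ask for a property of the measure itself that singles out the LQG measure. The answer given here is reflection positivity \cite{OS73}, a weak form of the spatial Markov property.

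Our starting point is the reconstruction of a field from its chaos. Berestycki, Sheffield and Sun \cite{BSS23} recovered the planar GFF from its subcritical chaos by mollifying the measure, taking the logarithm and centring. Vihko \cite{Vi24} extended this to all dimensions, to critical chaos, and to Gaussian fields perturbed by a H\"older continuous field. In both papers the measure is known in advance to come from a Gaussian field. The recipe, however, makes sense for any random measure of full support. We show that it converges for reflection positive, scale invariant measures, and that the limit is always a multiple of the GFF. The main task is then to decide when the measure is the exponential of this field. This does not always hold, and we determine exactly when it does.

Earlier characterizations of chaos measures assume a Gaussian or a multiplicative structure. Shamov \cite{Sh16} characterizes GMC among functions of a given Gaussian field. Allez, Rhodes and Vargas \cite{ARV13} solve a cascade equation with lognormal weights, and general weights lead to non-Gaussian solutions \cite{RSV14}. Biskup and Louidor \cite{BL20} characterize the critical LQG measure by axioms that include a Gibbs--Markov property with Gaussian factors. For fields, the GFF is characterized in \cite{BPR20,AP22} by symmetries and a decomposition into a harmonic function and an independent copy. In physics, conformal invariance and an Abelian operator product expansion have been used to argue that multifractal spectra are parabolic \cite{BWZ17,PG23}. Finally, it is a classical principle of quantum field theory that a field with a free two-point function is free (the Jost--Schroer theorem; see \cite{Po69} for the massless case). Related spectral arguments have recently given GFF limits for particular lattice height functions \cite{DKLM26,OA26}. We use this principle in one step of our proof.

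We now fix the setting. Let $d\geq2$. A \emph{random measure modulo constants} is a random Radon measure $\mu$ on $\R^d$ of full support, where measures that differ by a positive factor are identified. For open $U\subset\R^d$, let $\F(U)$ be the completed $\sigma$-algebra generated by the ratios $\mu(A)/\mu(A')$, where $A,A'\subset U$ are bounded, open and non-empty. Similarities, that is, compositions of translations, orthogonal maps and dilations, act on $\mu$ by push-forward. If $F$ is a function of $\mu$ and $s$ is a similarity, we write $F\circ s$ for $F(s_*\mu)$.

\begin{definition}[Admissible measure]
A random measure modulo constants is admissible if the following hold.
\begin{itemize}
\item[(A1)] \emph{Invariance.} Its law is invariant under all similarities.
\item[(A2)] \emph{Ergodicity.} Every event invariant under all translations has probability $0$ or $1$.
\item[(A3)] \emph{Reflection positivity.} If $H$ is an open half-space and $\theta$ is the reflection in $\partial H$, then $\E[F\cdot(F\circ\theta)]\geq0$ for every bounded real $\F(H)$-measurable $F$.
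\end{itemize}
\end{definition}

\begin{remark}\label{rem:markov}
Suppose that the law is invariant under $\theta$, and that $\F(H)$ and $\F(\theta H)$ are conditionally independent given a $\sigma$-algebra $\G$ whose events are fixed by $\theta$. Then $\E[F\cdot(F\circ\theta)]=\E[\E[F|\G]^2]\geq0$. This covers lattice measures $\sum_xe^{\phi(x)}\delta_x$, where $\phi$ is a nearest-neighbour Gibbs field on a finite graph symmetric about a hyperplane of sites. Unlike conditional independence, (A3) passes to limits in law.
\end{remark}

By the \emph{$\gamma$-LQG measure}, $\gamma\in[0,2]$, we mean the chaos ``$e^{\gamma h}\dd x$'' of the whole-plane GFF $h$; see Section~\ref{sec:gff}. Since $h$ is defined modulo additive constants, this is a random measure modulo constants. It is the Lebesgue measure for $\gamma=0$ and the critical chaos for $\gamma=2$.

\subsection{Main results}

To speak of moments of a measure that is defined up to a factor, we need a unit of mass. We use the geometric mean of the masses of small cubes. Let $S=(0,1)^d$, and for an open cube $Q$ let $\Dc_k(Q)$ be the set of its $2^{dk}$ open dyadic subcubes of generation $k$. Put
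\[
R_k:=2^{-dk}\mu(S)\Big/\prod_{Q\in\Dc_k(S)}\mu(Q)^{2^{-dk}}\ \geq1 .
\]
Our moment condition is the following.
\begin{itemize}
\item[(M)] For every $p\in(0,1)$ there is $C_p$ such that $\E[R_k^p]\leq C_p\exp(p\,\E[\log R_k])<\infty$ for all $k$.
\end{itemize}
For the LQG measure, $R_k/\exp(\E[\log R_k])$ converges to a multiple of the mass of $S$ when $h$ is normalized to have average zero on $S$. So (M) is the usual moment property of chaos, written without reference to a field.

\begin{maintheorem}\label{thm:A}
Let $\mu$ be a random measure modulo constants on $\R^d$.
\begin{enumerate}
\item If $d=2$, then $\mu$ is admissible and satisfies (M) if and only if it has the law of the $\gamma$-LQG measure for some $\gamma\in[0,2]$.
\item If $d\geq3$, then $\mu$ is admissible and satisfies (M) if and only if it is the Lebesgue measure.
\end{enumerate}
\end{maintheorem}

In particular, in the plane the axioms imply conformal covariance and a parabolic multifractal spectrum. For each $\alpha<1$ there is an admissible planar measure without atoms that satisfies the bound in (M) for all $p<\alpha$ and is not an LQG measure (Section~\ref{sec:diffuse}).

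Theorem~\ref{thm:A} follows from two results that need only logarithmic moments:
\begin{itemize}
\item[(L)] $\log\big(\mu(B_2(0))/\mu(B_1(0))\big)$ has finite moments of all orders.
\end{itemize}
Condition (M) implies (L). Under (L) we define the \emph{mean exponent} $q$ and the \emph{intermittency parameter} $\sigma\geq0$ by
\begin{equation}\label{eq:qsigma}
q:=\frac1{\log2}\,\E\Big[\log\frac{\mu(B_2(0))}{\mu(B_1(0))}\Big],\qquad
\sigma^2:=\lim_{|x|\to\infty}\frac1{2\log|x|}\Var\Big(\log\frac{\mu(B_1(x))}{\mu(B_1(0))}\Big).
\end{equation}

\begin{maintheorem}\label{thm:B}
Let $\mu$ be admissible and satisfy (L). Then the limit defining $\sigma$ exists and is finite. Let $\eta\in C_c(\R^d)$ be non-negative and non-zero, and let $\psi$ be bounded and compactly supported with $\int\psi=0$. Then
\[
\int\psi(x)\log\Big[\int\eta\Big(\frac{y-x}{\eps}\Big)\mu(\mathrm dy)\Big]\dd x\ \overset{\eps\to0}{\longrightarrow}\ X(\psi)
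\]
in $L^2$, and the limit does not depend on $\eta$. Moreover:
\begin{enumerate}
\item If $d\geq3$, then $\sigma=0$. If $\sigma=0$, then $X=0$.
\item If $d=2$ and $\sigma>0$, then $h:=X/\sigma$ is a whole-plane GFF. For every disc $D$, the family $\{h(\Delta g):g\in C_c^\infty(\R^2\setminus\overline D)\}$ is independent of $\F(D)$.
\end{enumerate}
\end{maintheorem}

The next theorem compares $\mu$ with the exponential of $X$. In the lognormal model the mean and the variance of the logarithm are tied by $q=2+\sigma^2/2$. For reflection positive measures this relation becomes an inequality, and equality of the two numbers determines the whole measure.

\begin{maintheorem}\label{thm:C}
Let $\mu$ be admissible and satisfy (L).
\begin{enumerate}
\item If $\sigma=0$, then $q\geq d$, with equality only for the Lebesgue measure.
\item If $d=2$ and $0<\sigma\leq2$, then $q\geq2+\sigma^2/2$. If equality holds, then $\mu$ is almost surely the $\sigma$-LQG measure of the field $h$ in Theorem~\ref{thm:B}.
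\item If $d=2$ and $\sigma>2$, then $q\geq2\sigma$.
\end{enumerate}
\end{maintheorem}

In the plane, every pair $(\sigma,q)$ allowed by these inequalities occurs (Section~\ref{sec:atomic}).

The proof of Theorem~\ref{thm:C} rests on an exact formula, Proposition~\ref{prop:entropy}, for the relative entropy between a subcritical chaos of $h$ and $\mu$ on the four quarters of a square. The formula involves $\mu$ only through $q$ and $\sigma$. It uses the stationarity across scales of size-biased laws, an idea going back to Kahane and Peyri\`ere \cite{KP76} and to Furstenberg (see \cite{Fu08}). In the critical case we let the parameter of the chaos increase to $2$. The mass then vanishes to first order, while the entropy vanishes to second order.

\subsection*{Structure of the paper and notation}
Section~\ref{sec:prelim} collects facts about the GFF and the first consequences of the axioms. In Section~\ref{sec:proofs} we prove Theorems~\ref{thm:A} and~\ref{thm:C} assuming Theorem~\ref{thm:B}, and then prove Theorem~\ref{thm:B}. Section~\ref{sec:examples} contains the examples showing sharpness.

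A \emph{weight} is a bounded, compactly supported Borel function $\eta\geq0$ that is bounded away from zero on some ball. We write $\ell(\eta):=\log\int\eta\dd\mu$ and $\ell(A):=\ell(\1_A)$, using the representative with $\mu(B_1(0))=1$. A combination $\sum_ic_i\ell(\eta_i)$ with $\sum_ic_i=0$ does not depend on the representative. It is $\F(U)$-measurable if all $\eta_i$ vanish outside $U$. The Fourier transform is $\hat f(k)=\int f(x)e^{-ik\cdot x}\dd x$. Discs and cubes are open, and $C$ denotes constants that may vary from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Gaussian free field and its chaos}\label{sec:gff}

In this subsection $d=2$. Let $\Hc$ be the Hilbert space of real tempered distributions with finite norm
\[
\|f\|^2:=\frac1{2\pi}\int|\hat f(k)|^2\frac{\dd k}{|k|^2}.
\]
Smooth compactly supported functions with integral zero are dense in $\Hc$, and for them $\|f\|^2=\iint f(x)f(y)\log|x-y|^{-1}\dd x\dd y$. We have $\langle f,\Delta g\rangle=-2\pi\int fg$ for $g\in C_c^\infty$. Similarities act on $\Hc$ by push-forward, unitarily and strongly continuously. The whole-plane GFF is the centred Gaussian process with $\E[h(f)h(f')]=\langle f,f'\rangle$.

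For open $U$, let $\Hc(U)$ be the closure of the functions in $C_c^\infty(U)$ with integral zero, and let $\G(U):=\sigma(h(f):f\in\Hc(U))$. If $D$ is a disc, shrinking and mollifying shows that $\Hc(D)$ consists of all $f\in\Hc$ supported in $\overline D$. Hence
\begin{equation}\label{eq:perp}
\Hc(D)^\perp=\overline{\{\Delta g:g\in C_c^\infty(\R^2\setminus\overline D)\}}.
\end{equation}

Let $r_D$ be the radius of $D$ and $\rho_D$ the uniform probability measure on $\partial D$. The field $h_D(f):=h(f-\rho_D\int f)$ on $D$ is $\G(D)$-measurable and has covariance $\log(r_D/|x-y|)$. For $\gamma\in[0,2]$ let
\[
M_D^\gamma(\mathrm dx):=\lim_{\eps\to0}c_\eps\,e^{\gamma h_{D,\eps}(x)-\frac{\gamma^2}2\E[h_{D,\eps}(x)^2]}\dd x
\]
be its chaos. Here $h_{D,\eps}$ is a mollification, $c_\eps=1$ for $\gamma<2$, and $c_\eps=\sqrt{\log\eps^{-1}}$ for $\gamma=2$.

If $D\subset D'$ are discs, the logarithmic potential of $\rho_D-\rho_{D'}$ equals $\log(r_{D'}/r_D)$ on $\overline D$ and has average zero on $\partial D'$. Thus $\rho_D-\rho_{D'}\in\Hc(D)^\perp$, and on $D$
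\begin{equation}\label{eq:scaling}
M_{D'}^\gamma=e^{\gamma N-\frac{\gamma^2}2\Var N}M_D^\gamma,\qquad N:=h(\rho_D-\rho_{D'}),\qquad\Var N=\log\frac{r_{D'}}{r_D}.
\end{equation}
So the measures $M_D^\gamma$ define a single random measure modulo constants on $\R^2$. This is the $\gamma$-LQG measure. Its construction commutes with similarities. We use the following known facts.

\begin{theorem}\label{thm:gmc}
Let $Q$ be a square with $\overline Q\subset D$.
\begin{enumerate}
\item For $\gamma\in(0,2]$, the mass $M_D^\gamma(Q)$ has finite moments of every order in $(-\infty,4/\gamma^2)$. For $\gamma<2$ its mean is $|Q|$.
\item There is $c>0$ such that $(2-t)^{-1}M_D^t(Q)\to cM_D^2(Q)$ in probability as $t\uparrow2$.
\end{enumerate}
\end{theorem}

For the first part see \cite{RV14,BP24}, and \cite{DRSV14,Pow21} when $\gamma=2$. The second part is \cite[Theorem 1.1]{APS19} for the zero boundary GFF. It applies to $h_D$, which is a zero boundary GFF plus an independent harmonic function.

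\begin{lemma}\label{lem:decor}
Let $D_1,D_2$ be discs of radius $r$ whose centres are at distance $R$. If $F_i\in L^2$ is $\G(D_i)$-measurable, then $|\Cov(F_1,F_2)|\leq C\min(1,r/R)\|F_1\|_{L^2}\|F_2\|_{L^2}$.
\end{lemma}

\begin{proof}
We may assume $R\geq8r$. The maximal correlation of two jointly Gaussian families equals their maximal linear correlation \cite[Chapter 10]{Ja97}. So it suffices to bound $\langle f_1,f_2\rangle$ for $f_i\in C_c^\infty(D_i)$ with integral zero. The logarithmic potential $u$ of $f_2$ satisfies $\|\nabla u\|_{L^2}\leq C\|f_2\|$ and is harmonic within distance $R/2$ of the centre $x_1$ of $D_1$. By the mean value property, $|\nabla u|\leq C\|f_2\|/R$ on $B_{2r}(x_1)$. Let $g$ be $u-u(x_1)$ times a cut-off at scale $r$ that equals $1$ on $D_1$ and vanishes outside $B_{2r}(x_1)$. Then
\[
|\langle f_1,f_2\rangle|=\Big|\int f_1g\Big|\leq C\|f_1\|\,\|\nabla g\|_{L^2}\leq C\frac rR\|f_1\|\,\|f_2\|.\qedhere
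\]
\end{proof}

\subsection{Consequences of invariance}

Let $\tau_x$ denote translation by $x$.

\begin{lemma}\label{lem:inv}
Assume (A1).
\begin{enumerate}
\item A fixed Borel set of Lebesgue measure zero almost surely has $\mu$-measure zero.
\item Condition (M) implies (L). Under (L), $\ell(\eta)-\ell(\eta')$ has all moments for any weights $\eta,\eta'$, and $\E[\ell(\eta\circ s^{-1})-\ell(\eta)]=q\log\lambda$ for every similarity $s$ of ratio $\lambda$.
\item Under (A2), for every centred $F\in L^2$ there is $S_F\in L^1(\R^d)$ with $\E[F\cdot(F\circ\tau_x)]=\int e^{ik\cdot x}S_F(k)\dd k$. In particular each $\tau_x$ with $x\neq0$ is mixing, and hence ergodic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $|A|=0$, then $\int\mu(A+x)\dd x=0$. The probability that $\mu(A+x)=0$ does not depend on $x$, so it equals $1$.

(2) For $Q\in\Dc_1(S)$ we have $R_1\geq2^{-d}(\mu(S)/\mu(Q))^{2^{-d}}$. So under (M), $\ell(S)-\ell(Q)$ has all moments. By invariance and iteration the same holds for any cube and any of its dyadic subcubes. Taking a cube containing $B_2(0)$ and a subcube inside $B_1(0)$ gives (L).

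Any weight is bounded above and below by positive multiples of indicators of balls, and any ball lies in a concentric dilate of any other. Iterating (L) therefore gives the moments. By invariance, $c(s):=\E[\ell(\eta\circ s^{-1})-\ell(\eta)]$ does not depend on $\eta$, and so $c$ is a homomorphism to $\R$. It vanishes on reflections, hence on all isometries. It is monotone in $\lambda$, so $c(s)=q\log\lambda$.

(3) Let $\Pi$ be the projection-valued measure of the translation group on $L^2$. By (A2), $\Pi(\{0\})$ is the projection onto constants. Let $\nu$ be a finite measure on $\R^d\setminus\{0\}$ with the same null sets as $\Pi$. By (A1), these null sets are preserved by the group $\R_+\times SO(d)$. If $|A|=0$ and $k\neq0$, then $gk\notin A$ for Haar-almost every $g$ in this group. By Fubini, $\nu(g^{-1}A)=0$ for some $g$, and so $\nu(A)=0$. Mixing follows from the Riemann--Lebesgue lemma.
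\end{proof}

\subsection{A consequence of reflection positivity}

Let $\mu$ be admissible and satisfy (L). Fix a radial $\chi\in C_c^\infty(B_1(0))$ with integral one and define the smoothed logarithm
\[
L_r(x):=\int r^{-d}\chi\Big(\frac{y-x}r\Big)\ell(B_r(y))\dd y .
\]
Let $Z$ be a real linear combination of $L_r$ and $L_s$ with $s\leq r$. This field is smooth in $L^2$ and has stationary increments. The gradient $\nabla Z(x)$ is $\F(B_{2r}(x))$-measurable. The function $V(x):=\E[(Z(x)-Z(0))^2]$ is smooth and radial, say $V(x)=v(|x|)$. We put
\[
\Lambda_Z(x):=\tfrac12\Delta V(x)=\E[\nabla Z(0)\cdot\nabla Z(x)].
\]
The next lemma is a form of the K\"all\'en--Lehmann representation. We give the proof because $Z$ is not a point field and only its increments are stationary.

\begin{lemma}\label{lem:KL}
For $|x|>4r$ we have $v'(|x|)\geq0$ and $\Lambda_Z(x)\leq0$.
\end{lemma}

\begin{proof}
Write $x=(t,y)\in\R\times\R^{d-1}$, and fix $t_0>4r$. The function $K(x):=-\partial_t^2V(x)=-2\E[\partial_tZ(0)\partial_tZ(x)]$ is bounded and continuous. The reflection $\theta$ in $\{t=0\}$ maps $\partial_tZ(x)$ to $-\partial_tZ(\theta x)$. Property (A3) extends to complex square integrable variables. Applying it to $\sum_jc_j\partial_tZ(t_0/2+s_j,y_j)$ with $s_j\geq0$ gives
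\[
\sum_{j,l}c_j\overline{c_l}\,K(t_0+s_j+s_l,\,y_j-y_l)\geq0 .
\]
On the Hilbert space defined by this kernel, shifts in $s$ form a self-adjoint contraction semigroup that commutes with the unitary shifts in $y$; see \cite[Section 6.1]{GJ87}. The spectral theorem gives a finite positive measure $m$ on $[0,\infty)\times\R^{d-1}$ with
\begin{equation}\label{eq:laplace}
K(t,y)=\int e^{-(t-t_0)E+ip\cdot y}\,m(\mathrm dE,\mathrm dp),\qquad t\geq t_0 .
\end{equation}
Since $-v''(t)=K(t,0)$, the function $-v''$ is non-negative and non-increasing on $[t_0,\infty)$. As $v\geq0$, it follows that $v'$ is non-negative and bounded there, and that $v''(t)\to0$. Also $v$ extends holomorphically to $\{\operatorname{Re}t>t_0\}$.

We claim that $|p|\leq E$ holds $m$-almost everywhere. For a unit vector $e\in\R^{d-1}$,
\[
K(t,ze)=-v''(\varrho)\frac{t^2}{\varrho^2}-v'(\varrho)\frac{z^2}{\varrho^3},\qquad\varrho=\sqrt{t^2+z^2}.
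\]
The right side is holomorphic in the disc $|z|^2<t^2-t_0^2$, where $\operatorname{Re}\varrho>t_0$. If the Fourier transform of a finite positive measure extends holomorphically to a disc around $0$, its integral formula remains valid in that disc \cite[Theorem 7.1.1]{Lu70}. So for $\lambda\in(0,1)$ and large $t$ we may take $z=-i\lambda t$ in \eqref{eq:laplace}. Then $\varrho=t\sqrt{1-\lambda^2}$, and we see that $\int e^{t(\lambda p\cdot e-E)}\dd m$ stays bounded as $t\to\infty$. Hence $\lambda p\cdot e\leq E$ almost everywhere, which proves the claim.

It follows that for $t>t_0$,
\[
-\partial_t^2\Delta V(t,0)=\Delta K(t,0)=\int(E^2-|p|^2)e^{-(t-t_0)E}\dd m\geq0 .
\]
So $\Delta V(t,0)=v''(t)+(d-1)v'(t)/t$ is concave on $(t_0,\infty)$ and tends to zero at infinity. Such a function is non-positive.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:C} assuming Theorem \ref{thm:B}}

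Let $\mu$ be admissible and satisfy (L). The formula in Theorem~\ref{thm:B} shows that the map $\mu\mapsto X$ commutes with similarities, and that $X(\psi)$ is $\F(U)$-measurable when $\psi$ has compact support in $U$.

Suppose that $\sigma>0$. Then $\G(D)\subset\F(D)$ for every disc $D$. By \eqref{eq:perp} and Theorem~\ref{thm:B}, the restriction of $h$ to $\Hc(D)^\perp$ is independent of $\F(D)$. This restriction and $\G(D)$ together generate $h$. Therefore
\begin{equation}\label{eq:local}
\E[F\,|\,h]=\E[F\,|\,\G(D)]\qquad\text{for every integrable $\F(D)$-measurable $F$.}
\end{equation}

For a square $Q$, let $D_Q$ be the concentric disc whose radius is the side length of $Q$. Then $\overline Q\subset D_Q$, and $D_{Q'}\subset D_Q$ for all dyadic subsquares $Q'$ of $Q$. We abbreviate $\rho_Q:=\rho_{D_Q}$ and $M_Q^t:=M^t_{D_Q}$. For $Q\in\Dc_1(S)$ the variable
\[
N_Q:=h(\rho_Q-\rho_S)
\]
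is centred Gaussian with variance $\log2$, and it is independent of $\F(D_Q)$.

For a cube $Q$, let $u_Q:=\1_Q/|Q|$ and let $a_k(Q)$ be the average of $\ell(Q')$ over $Q'\in\Dc_k(Q)$. Define
\[
J_k(Q):=\ell(Q)-a_k(Q)-qk\log2,\qquad Y_k(Q):=J_k(Q)+X(u_Q-\rho_Q).
\]
When $\sigma=0$, in any dimension, the terms $X(u_Q-\rho_Q)$ and $\sigma N_Q$ are read as zero. By Lemma~\ref{lem:inv}, $J_k(Q)$ and $Y_k(Q)$ are centred, have all moments, and have laws that do not depend on $Q$. In the plane they are $\F(D_Q)$-measurable. Note that
\begin{equation}\label{eq:JR}
J_k(S)=\log R_k-\E[\log R_k],\qquad\E[\log R_k]=(q-d)k\log2 .
\end{equation}

\begin{lemma}\label{lem:step}
For $Q\in\Dc_1(S)$,
\begin{equation}\label{eq:step}
\log\frac{\mu(Q)}{\mu(S)}=\sigma N_Q-q\log2+Y_k(Q)-Y_{k+1}(S)+\delta_k(Q),
\end{equation}
where $\delta_k(Q)\to0$ in $L^2$ as $k\to\infty$.
\end{lemma}

\begin{proof}
By the definitions, \eqref{eq:step} holds with $\delta_k(Q)=a_k(Q)-a_{k+1}(S)-X(u_Q-u_S)$. Take $\eta$ as in Theorem~\ref{thm:B}, let $\eps=2^{-k-1}$ and put $\ell_\eps(x):=\ell(\eta((\cdot-x)/\eps))$. Consider the variables
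\[
\ell(Q')-\int u_{Q'}(x)\ell_\eps(x)\dd x,\qquad Q'\in\Dc_{k+1}(S).
\]
By scaling, they are distributed as a block of one fixed stationary, square integrable family indexed by $\Z^d$. This family is ergodic by Lemma~\ref{lem:inv}. So the averages over $\Dc_k(Q)$ and over $\Dc_{k+1}(S)$ tend to the same constant in $L^2$. Their difference is $a_k(Q)-a_{k+1}(S)-\int(u_Q-u_S)\ell_\eps$, and the last integral tends to $X(u_Q-u_S)$ by Theorem~\ref{thm:B}.
\end{proof}

We do not know that $Y_k(Q)$ converges, because the axioms give no rate of mixing. After conditioning on $h$, a rate comes from the GFF.

\begin{lemma}\label{lem:w}
Let $\sigma>0$. As $k\to\infty$, $\E[Y_k(Q)\,|\,h]$ converges in every $L^p$, $p<\infty$, to a $\G(D_Q)$-measurable variable $w(Q)$.
\end{lemma}

\begin{proof}
The difference $Y_{k+1}(Q)-Y_k(Q)$ is the average of $J_1(Q')$ over $Q'\in\Dc_k(Q)$. The variables $\E[J_1(Q')\,|\,h]$ are centred and uniformly bounded in every $L^p$. By \eqref{eq:local} they are $\G(D_{Q'})$-measurable. Lemma~\ref{lem:decor} bounds the variance of their average by
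\[
C\,4^{-k}\sum_{n\in\Z^2,\ |n|\leq2^{k+1}}\frac1{1+|n|}\leq C2^{-k}.
\]
By interpolation, the averages decay geometrically in every $L^p$. Measurability follows from \eqref{eq:local}.
\end{proof}

For a measure $\nu$ that gives finite positive mass to each $Q\in\Dc_1(S)$ and no mass to their boundaries, put
\[
\mathrm{Ent}(\nu\,|\,\mu):=\sum_{Q\in\Dc_1(S)}\nu(Q)\log\frac{\nu(Q)/\nu(S)}{\mu(Q)/\mu(S)}.
\]
This is $\nu(S)$ times a relative entropy. It is non-negative, and it vanishes exactly when $\nu$ and $\mu$ split $S$ in the same proportions.

\begin{proposition}\label{prop:entropy}
Let $d=2$ and $\sigma>0$. For every $t\in(0,2)$,
\[
\E\big[\mathrm{Ent}(M_S^t\,|\,\mu)\big]=\Big(q-2-\sigma t+\frac{t^2}2\Big)\log2 .
\]
\end{proposition}

\begin{proof}
Let $m(Q):=M_Q^t(Q)/|Q|$. By Theorem~\ref{thm:gmc}, it has mean one, a finite moment of some order above one, and all negative moments. Put $b(Q):=\log m(Q)-w(Q)$. The pair $(m(Q),b(Q))$ is $\G(D_Q)$-measurable and $m(Q)b(Q)$ is integrable. The law of the pair does not depend on $Q$, because its construction from $\mu$ commutes with similarities.

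Let $Q\in\Dc_1(S)$. By \eqref{eq:scaling},
\[
M_S^t(Q)=\tfrac14e^{tN_Q-\frac{t^2}2\log2}\,m(Q),\qquad M_S^t(S)=m(S).
\]
Conditioning \eqref{eq:step} on $h$ and letting $k\to\infty$ gives
\[
\E\Big[\log\frac{\mu(Q)}{\mu(S)}\,\Big|\,h\Big]=\sigma N_Q-q\log2+w(Q)-w(S).
\]
Since $M_S^t$ is a function of $h$, we obtain
\[
\E\big[\mathrm{Ent}(M_S^t\,|\,\mu)\big]=\sum_{Q\in\Dc_1(S)}\E\Big[M_S^t(Q)\Big((t-\sigma)N_Q+\Big(q-2-\frac{t^2}2\Big)\log2+b(Q)-b(S)\Big)\Big].
\]
The variable $N_Q$ is independent of $(m(Q),b(Q))$. Hence
\[
\E[M_S^t(Q)]=\tfrac14,\qquad\E[M_S^t(Q)N_Q]=\tfrac t4\log2,\qquad\E[M_S^t(Q)b(Q)]=\tfrac14\E[m(S)b(S)].
\]
Also $\sum_Q\E[M_S^t(Q)b(S)]=\E[m(S)b(S)]$. The terms with $b$ cancel, and what remains is $\big((t-\sigma)t+q-2-t^2/2\big)\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We begin with an observation. Let $\nu$ be the Lebesgue measure or an LQG measure of $h$, and suppose that $\nu$ and $\mu$ almost surely split $S$ in the same proportions. By (A1), they do so for every dyadic subcube of every cube $(-2^n,2^n)^d$. Neither measure charges the boundaries of these cubes, by Lemma~\ref{lem:inv}. Hence $\mu=\nu$ modulo constants.

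Let $\sigma=0$. By the inequality of arithmetic and geometric means, $R_1\geq1$, with equality only if all $Q\in\Dc_1(S)$ have the same mass. Part (1) follows from \eqref{eq:JR} and the observation.

If $0<\sigma<2$, take $t=\sigma$ in Proposition~\ref{prop:entropy}. The right side is $(q-2-\sigma^2/2)\log2$, which is therefore non-negative. If it is zero, then $\mathrm{Ent}(M_S^\sigma\,|\,\mu)=0$ almost surely, and the observation applies.

If $\sigma\geq2$, letting $t\uparrow2$ gives $q\geq2\sigma$. It remains to treat the equality case $\sigma=2$, $q=4$. Since $\mathrm{Ent}$ is homogeneous of degree one in its first argument, Proposition~\ref{prop:entropy} gives
\[
\E\Big[\mathrm{Ent}\Big(\frac{M_S^t}{2-t}\,\Big|\,\mu\Big)\Big]=\frac{2-t}2\log2 .
\]
By Theorem~\ref{thm:gmc}, the variable inside the expectation converges in probability to $c\,\mathrm{Ent}(M_S^2\,|\,\mu)$ as $t\uparrow2$. By Fatou's lemma the limit vanishes almost surely, and the observation applies again.
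\end{proof}

The moment condition supplies the opposite inequality between $q$ and $\sigma$.

\begin{lemma}\label{lem:moment}
If $\mu$ is admissible and satisfies (M), then $qp<d+\sigma^2p^2/2$ for every $p\in(0,1)$.
\end{lemma}

\begin{proof}
Let $\kappa:=\sum_{Q\in\Dc_1(S)}(\mu(Q)/\mu(S))^p\leq2^d$. By \eqref{eq:step},
\[
\kappa\,e^{pY_{k+1}(S)}=2^{-qp}\sum_{Q\in\Dc_1(S)}e^{pY_k(Q)+p\sigma N_Q}\,e^{p\delta_k(Q)}.
\]
Apply (M) with an exponent in $(p,1)$, together with \eqref{eq:JR} and H\"older's inequality for the lognormal factors. This shows that the left side and the variables $e^{pY_k(Q)+p\sigma N_Q}$ are uniformly integrable in $k$. Since $\delta_k(Q)\to0$ in probability, removing the factors $e^{p\delta_k(Q)}$ changes the expectation of the right side by $o(1)$. Let $\beta_k:=\E[e^{pY_k(S)}]$, a bounded sequence. As $N_Q$ is independent of $Y_k(Q)$,
\begin{equation}\label{eq:beta}
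\E[\kappa\,e^{pY_{k+1}(S)}]=\lambda\beta_k+o(1),\qquad\lambda:=2^{\,d-qp+\sigma^2p^2/2}.
\end{equation}
Let $x\leq1/2$ be the smallest of the ratios $\mu(Q)/\mu(S)$. Then $\kappa-1\geq x^p-x\geq(1-2^{p-1})x^p$, so $\log(\kappa-1)$ is integrable. Since $Y_{k+1}(S)$ is centred, Jensen's inequality gives
\[
\E[(\kappa-1)e^{pY_{k+1}(S)}]\geq e^{\E[\log(\kappa-1)]}=:c_0>0 .
\]
By \eqref{eq:beta}, $\beta_{k+1}+c_0\leq\lambda\beta_k+o(1)$. Taking the upper limit shows that $\lambda>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mu$ be admissible and satisfy (M), and hence (L). If $\sigma>2$, then $d=2$, and Lemma~\ref{lem:moment} with $p=2/\sigma$ gives $q<2\sigma$. This contradicts Theorem~\ref{thm:C}, so $\sigma\leq2$. Letting $p\uparrow1$ in the lemma gives $q\leq d+\sigma^2/2$. Thus equality holds in Theorem~\ref{thm:C}. So $\mu$ is the Lebesgue measure if $\sigma=0$, which is the only possibility for $d\geq3$, and it is the $\sigma$-LQG measure otherwise.

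Conversely, the Lebesgue measure clearly satisfies all the conditions. Let $\mu$ be the $\gamma$-LQG measure with $\gamma\in(0,2]$. Property (A1) is inherited from the GFF, and (A2) follows from Lemma~\ref{lem:decor}. Given the trace of the GFF on a line, its two sides are independent, and the reflection fixes the trace. So (A3) follows as in Remark~\ref{rem:markov}.

To check (M), let $U_Q:=e^{-\gamma h(u_Q-\rho_Q)}M_Q^\gamma(Q)/|Q|$. Its law does not depend on $Q$, and it has moments of all orders in $(-\infty,1)$. For $Q\in\Dc_k(S)$, \eqref{eq:scaling} gives
\[
\log M_S^\gamma(Q)=-\Big(2+\frac{\gamma^2}2\Big)k\log2+\gamma h(u_Q-\rho_S)+\log U_Q .
\]
The average of $u_Q$ over $\Dc_k(S)$ is $u_S$. Hence $q=2+\gamma^2/2$ and
\begin{equation}\label{eq:converse}
J_k(S)=\log U_S-4^{-k}\sum_{Q\in\Dc_k(S)}\log U_Q .
\end{equation}
For $p<1$, choose conjugate exponents $a,a'\in(1,\infty)$ with $ap<1$. By the inequalities of H\"older and Jensen, $\E[e^{pJ_k(S)}]\leq\E[U_S^{ap}]^{1/a}\,\E[U_S^{-a'p}]^{1/a'}$, which proves (M). The first part of the proof now also shows that $\sigma=\gamma$.
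\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

We first construct $X$, then show that it is Gaussian, and finally prove the independence statement. We write $Z(\psi):=\int\psi Z$, where $\psi$ is as in the theorem.

\subsubsection{Construction of the field}

It suffices to work with the smoothed logarithms $L_r$. Indeed, $\ell(B_1(x))-L_1(x)$ is stationary and square integrable, so $L_1$ may be used in the definition of $\sigma$. Next let $F$ be $\ell(\eta)-L_1(0)$ minus its mean. By scaling and Lemma~\ref{lem:inv}, the difference between the integral in Theorem~\ref{thm:B} and $L_\eps(\psi)$ has second moment $\int|\hat\psi(k/\eps)|^2S_F(k)\dd k$. This tends to zero by dominated convergence.

Let $d\geq3$ and $Z=L_1$. By Lemma~\ref{lem:KL}, $t^{d-1}v'(t)$ is non-negative and non-increasing for $t>4$. So $v$ has a finite limit at infinity, and $\sigma=0$. By dominated convergence,
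\[
\E[L_r(\psi)^2]=-\tfrac12\iint\psi(x)\psi(y)\,v(|x-y|/r)\dd x\dd y\longrightarrow0\qquad(r\to0).
\]

From now on $d=2$. Let $Z$ be as in Lemma~\ref{lem:KL}. For $t>4r$ we have $\int_{B_t(0)}\Lambda_Z=\pi tv'(t)\geq0$, while $\Lambda_Z\leq0$ outside $B_{4r}(0)$. So $\Lambda_Z$ is integrable. Its Fourier transform $G_Z$ is bounded, continuous and non-negative, and
\begin{equation}\label{eq:G0}
v(t)=\pi^{-1}G_Z(0)\log t+o(\log t)\qquad(t\to\infty).
\end{equation}
The spectral representation of fields with stationary increments gives
\begin{equation}\label{eq:var}
\E[Z(\psi)^2]=\frac1{(2\pi)^2}\int|\hat\psi(k)|^2G_Z(k)\frac{\dd k}{|k|^2}.
\end{equation}
Write $G:=G_{L_1}$. By \eqref{eq:G0}, the limit in \eqref{eq:qsigma} exists and $G(0)=2\pi\sigma^2$. By scaling, $\Lambda_{L_r}(x)=r^{-2}\Lambda_{L_1}(x/r)$ and $G_{L_r}(k)=G(rk)$. So $\E[L_r(\psi)^2]\to\sigma^2\|\psi\|^2$ as $r\to0$.

We show that $L_r(\psi)$ is Cauchy. Let $Z=L_r-L_s$ with $s\leq r$. This field is stationary and square integrable, so $G_Z(0)=0$ by \eqref{eq:G0}. Both $G_Z(k)$ and, for $|x|>4r$, $-\Lambda_Z(x)$ are non-negative quadratic forms on the span of $L_r$ and $L_s$. Hence, for $R\geq4$,
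\[
G_Z\leq4\|G\|_\infty,\qquad\int_{|x|>Rr}|\Lambda_Z|\leq4T(R),\qquad\text{where }T(R):=\int_{|x|>R}|\Lambda_{L_1}| .
\]
The Fourier transform of $\Lambda_Z\1_{\{|x|\leq Rr\}}$ is therefore bounded by a constant $C$ independent of $r$, $s$ and $R$. By Bernstein's inequality its gradient is at most $CRr$. We obtain
\[
G_Z(k)=G_Z(k)-G_Z(0)\leq8T(R)+CRr|k| .
\]
Since $T(R)\to0$ as $R\to\infty$, this shows that $\sup_{s\leq r}G_{L_r-L_s}(k)\to0$ as $r\to0$ for each $k$. By \eqref{eq:var} and dominated convergence, $L_r(\psi)$ converges in $L^2$. The limit $X(\psi)$ is centred and linear in $\psi$, and $\E[X(\psi)^2]=\sigma^2\|\psi\|^2$.

This completes the proof if $\sigma=0$. Otherwise $h=X/\sigma$ extends to a linear isometry from $\Hc$ into $L^2$ that commutes with similarities, and $h(f)$ is $\F(U)$-measurable for $f\in\Hc(U)$. We do not yet know that $h$ is Gaussian.

\subsubsection{The field is Gaussian}

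The first step is the null vector argument of the Jost--Schroer theorem.

\begin{lemma}\label{lem:harm}
Let $U$ be an open half-plane or a disc, and let $g\in C_c^\infty(\R^2\setminus\overline U)$. Then $\E[h(\Delta g)\,|\,\F(U)]=0$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $g$ is supported in an open half-plane $H$ with $U\subset\theta H$. The variable $F=h(\Delta g)$ is $\F(H)$-measurable. The supports of $g$ and $g\circ\theta$ are disjoint, so
\[
\E[F\cdot(F\circ\theta)]=\langle\Delta g,\Delta(g\circ\theta)\rangle=0 .
\]
By (A3), the symmetric bilinear form $\E[F\cdot(F'\circ\theta)]$ on $L^2(\F(H))$ is non-negative. The Cauchy--Schwarz inequality gives $\E[F\cdot(F'\circ\theta)]=0$ for all $F'$. Thus $F$ is orthogonal to $L^2(\F(\theta H))$.
\end{proof}

We now express $h$ through two noises, each of which is a martingale in one coordinate direction. Let $|\partial_j|$ be the Fourier multiplier $|k_j|$, and put
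\[
A_1:=|\partial_2|-\partial_1,\qquad A_2:=|\partial_1|-\partial_2,\qquad W_j(f):=(2\pi)^{-1/2}h(A_jf).
\]
The symbols of $A_1$ and $A_2$ have modulus $|k|$. So $A_j$ maps $L^2(\R^2)$ onto $\Hc$, and $\E[W_j(f)^2]=\|f\|_{L^2}^2$. The law of $W_j$ is invariant under translations of $f$ and under $f\mapsto\lambda^{-1}f(\cdot/\lambda)$.

\begin{lemma}\label{lem:mart}
Let $f\in L^2(\R^2)$ and $a\in\R$. If $f$ vanishes on $\{x_j>a\}$, then $W_j(f)$ is $\F(\{x_j<a\})$-measurable. If $f$ vanishes on $\{x_j<a\}$, then $\E[W_j(f)\,|\,\F(\{x_j<a\})]=0$.
\end{lemma}

\begin{proof}
Take $j=1$, and let $\mathsf H$ be the Hilbert transform in $x_2$. Then $A_1f$ is the divergence of the $L^2$ vector field $(-f,\mathsf Hf)$. In the first case this field vanishes on $\{x_1>a\}$. Approximating it in $L^2$ by smooth fields with compact support in $\{x_1<a\}$ shows that $A_1f\in\Hc(\{x_1<a\})$.

For the second case, let $f=(|\partial_2|+\partial_1)g$ with $g\in C_c^\infty(\{x_1>a\})$. Then $A_1f=-\Delta g$ and Lemma~\ref{lem:harm} applies. Such $f$ are dense in $L^2(\{x_1>a\})$. Indeed, a function orthogonal to all of them solves $\partial_1u=|\partial_2|u$ there. Its Fourier transform in $x_2$ is then $c(k_2)e^{|k_2|x_1}$, which is square integrable only if $c=0$.
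\end{proof}

\begin{lemma}\label{lem:gauss}
The process $h$ is a whole-plane GFF.
\end{lemma}

\begin{proof}
We use the martingale property in the second direction to compute the quadratic variation in the first. By a step function we mean a compactly supported function on $\R$ that is constant on each $[n,n+1)$, $n\in\Z$. Let $u,\varphi$ be step functions and $\varphi_N:=N^{-1/2}\varphi(\cdot/N)$ for integers $N\geq1$.

\emph{Step 1: long thin rectangles.} The ratio $(|k_2|-ik_1)/(|k_1|-ik_2)$ of the symbols of $A_1$ and $A_2$ has modulus one and tends to $-i\operatorname{sgn}k_1$ as $k_2\to0$. Let $\tilde u$ be the Hilbert transform of $u$. By Plancherel's theorem and dominated convergence,
\[
W_1(u\otimes\varphi_N)-W_2(\tilde u\otimes\varphi_N)\to0\quad\text{in }L^2\qquad(N\to\infty).
\]
By Lemmas~\ref{lem:mart} and~\ref{lem:inv}, the variables $W_2(\tilde u\otimes\1_{[n,n+1)})$, $n\in\Z$, form a stationary ergodic martingale difference sequence with variance $\|u\|_{L^2}^2$. The invariance principle for such sequences \cite[Theorem 18.3]{Bi99} shows that $W_1(u\otimes\varphi_N)$ converges in law to a centred Gaussian of variance $\|u\|_{L^2}^2\|\varphi\|_{L^2}^2$.

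\emph{Step 2: quadratic variation.} Put $\xi_{N,n}:=\sqrt N\,W_1(\1_{[n/N,(n+1)/N)}\otimes\varphi)$. By scaling, this stationary sequence has the same law as $(W_1(\1_{[n,n+1)}\otimes\varphi_N))_{n\in\Z}$. Step 1 and the Cram\'er--Wold device show that any $m$ consecutive terms converge in law to independent centred Gaussians of variance $\|\varphi\|_{L^2}^2$. The second moments equal those of the limit, so the squares $\xi_{N,n}^2$ are uniformly integrable. Splitting $\{0,\dots,N-1\}$ into blocks of length $m$, we get
\[
\limsup_{N\to\infty}\E\Big|\frac1N\sum_{n=0}^{N-1}\xi_{N,n}^2-\|\varphi\|_{L^2}^2\Big|\leq\sqrt{2/m}\,\|\varphi\|_{L^2}^2 .
\]
Since $m$ is arbitrary, the left side is zero.

\emph{Step 3: conclusion.} Let $f=\sum_i\1_{[i,i+1)}\otimes\varphi^{(i)}$ be a finite sum with step functions $\varphi^{(i)}$. Cut $f$ into vertical strips of width $1/N$. By Lemma~\ref{lem:mart}, this writes $W_1(f)$ as a sum of martingale differences. By Step 2, the sum of their squares tends to $\|f\|_{L^2}^2$ in $L^1$, and uniform integrability gives the Lindeberg condition. The martingale central limit theorem \cite[Theorem 3.2]{HH80} shows that the sums converge in law to a Gaussian. They all equal $W_1(f)$, so $W_1(f)$ is Gaussian.

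By scaling, the same holds for step functions on finer grids, and by density it holds for all $f\in L^2(\R^2)$. Thus $h(f)$ is Gaussian for every $f\in\Hc$. As $h$ is linear, centred and isometric, it is a GFF.
\end{proof}

\subsubsection{Independence from the measure inside a disc}

The last step uses martingales along growing discs, in the spirit of \cite{BPR20,AP22}. Let $D$ be a disc, $D_s$ its concentric dilate by $e^s$, and $P_s$ the orthogonal projection of $\Hc$ onto $\Hc(D_s)$. The $P_s$ are conjugates of $P_0$ by dilations, so they are strongly continuous in $s$. They increase to the identity as $s\to\infty$.

Fix $f\in\Hc(D)^\perp$ and put $I_s:=h(P_sf)$ for $s\geq0$. Then $I_0=0$, and $I_s$ is $\F(D_s)$-measurable. By \eqref{eq:perp} and Lemma~\ref{lem:harm}, $I_s=\E[h(f)\,|\,\F(D_s)]$. So $I$ is a martingale for the filtration $(\F(D_s))_{s\geq0}$.

By Lemma~\ref{lem:gauss}, $I$ is also a Gaussian process with independent increments and continuous variance $\|P_sf\|^2$. It therefore has a continuous version with quadratic variation $\|P_sf\|^2$. The quadratic variation is determined by the path, so it is the same in the filtration $(\F(D_s))$. Hence $\exp(iI_s+\frac12\|P_sf\|^2)$ is a bounded martingale in that filtration. Letting $s\to\infty$ gives
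\[
\E\big[e^{ih(f)}\,\big|\,\F(D)\big]=e^{-\|f\|^2/2}\qquad\text{for all }f\in\Hc(D)^\perp .
\]
So the restriction of $h$ to $\Hc(D)^\perp$ is independent of $\F(D)$. This completes the proof of Theorem~\ref{thm:B}. \qed

\section{Examples}\label{sec:examples}

We give two families of admissible planar measures that satisfy (L) but not (M). Fix $\alpha\in(0,1)$. A positive variable $T$ is \emph{standard stable} if $\E[e^{-\lambda T}]=e^{-\lambda^\alpha}$. Such a variable has moments of all orders in $(-\infty,\alpha)$.

\subsection{Atomic measures attain all the allowed exponents}\label{sec:atomic}

The following measures are of the type introduced in \cite{BJRV13}. Let $\nu$ be the $\gamma$-LQG measure of $h$, with $\gamma\in[0,2]$. Given $h$, let $\mu$ be the purely atomic measure with
\[
\E[e^{-\int f\dd\mu}\,|\,h]=e^{-\int f^\alpha\dd\nu},\qquad f\geq0 .
\]
Multiplying $\nu$ by a constant multiplies $\mu$ by a constant in law. So $\mu$ is well defined modulo constants and satisfies (A1). Given $h$, the restrictions of $\mu$ to disjoint sets are independent. If $F$ is $\F(U)$-measurable, then $\E[F\,|\,h]$ depends only on $\nu|_U$ modulo constants. Hence (A2) and (A3) follow from the mixing and the reflection positivity of $\nu$.

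We have $\mu(A)=\nu(A)^{1/\alpha}T_A$ with $T_A$ standard stable. So (L) holds, and
\[
\sigma=\frac\gamma\alpha,\qquad q=\frac{2+\gamma^2/2}\alpha=\frac2\alpha+\frac{\alpha\sigma^2}2 .
\]
Let $\alpha=1$ stand for $\mu=\nu$. For fixed $\sigma\geq0$, the parameter $\alpha$ then ranges over $(0,\min(1,2/\sigma)]$, and $q$ takes every value allowed by Theorem~\ref{thm:C}. The choice $\alpha=\gamma^2/4$ with $0<\gamma<2$ gives an atomic measure with $q=2+\sigma^2/2$ and $\sigma>2$. So the restriction $\sigma\leq2$ in the equality statement is needed.

\subsection{The moment condition is sharp for measures without atoms}\label{sec:diffuse}

We superpose infinitely many independent LQG measures with $\gamma=1$. Write $M_D:=M_D^1$. For bounded $f\geq0$ with compact support in a disc $D$, put
\[
\Psi(f):=r_D^{\alpha(1-\alpha)/2}\,\E[M_D(f)^\alpha].
\]
By \eqref{eq:scaling}, this does not depend on $D$. Let $(w_i)$ be a Poisson process on $(0,\infty)$ with intensity $\alpha w^{-1-\alpha}\dd w/\Gamma(1-\alpha)$, and let $M_D^{(i)}$ be independent copies of $M_D$. The measure $r_D^{(1-\alpha)/2}\sum_iw_iM_D^{(i)}$ on $D$ has Laplace functional $e^{-\Psi}$. These laws are consistent as $D$ varies. They define a random measure $\mu$ on $\R^2$ with full support and no atoms.

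\begin{proposition}
The measure $\mu$ is admissible and satisfies (L), with $\sigma=0$ and $q=2+(1-\alpha)/2$. It satisfies the bound in (M) for every $p<\alpha$, and it is not an LQG measure.
\end{proposition}

\begin{proof}
If $s$ is a similarity of ratio $\lambda$, then $\Psi(f\circ s^{-1})=\lambda^{\alpha q}\Psi(f)$ with the stated $q$. This gives (A1). The mass of each ball or square is a deterministic multiple of a standard stable variable. This gives (L) and the values of $q$ and $\sigma$, which are not those of any LQG measure. It also shows that \eqref{eq:converse} holds with standard stable variables $U_Q$. The argument following \eqref{eq:converse} then gives the moment bound for $p<\alpha$.

For (A2), let $f,g\geq0$ be bounded with compact support in the unit disc, and let $g_x:=g(\cdot-x)$ with $|x|\geq2$. Take $D=B_r(0)$ with $r=2|x|$. Let $N,N'$ be the Gaussian variables in \eqref{eq:scaling} for $B_1(0)\subset D$ and $B_1(x)\subset D$. They have variance $\log r$ and covariance $\log2$. Since $0\leq a^\alpha+b^\alpha-(a+b)^\alpha\leq(ab)^{\alpha/2}$,
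\[
0\leq\Psi(f)+\Psi(g_x)-\Psi(f+g_x)\leq r^{-\alpha^2/2}\,\E\Big[e^{\frac\alpha2(N+N')}\big(M_{B_1(0)}(f)M_{B_1(x)}(g_x)\big)^{\alpha/2}\Big]\leq Cr^{-\alpha^2/8}.
\]
The last step uses H\"older's inequality with exponents $3/2$ and $3$, and Theorem~\ref{thm:gmc}. By scaling, the same decay holds for arbitrary compact supports. So $\mu$ is mixing under translations.

For (A3), let $H=\{x_1>0\}$, let $f_1,\dots,f_m\in C_c(H)$ be non-negative, and let $D$ be a disc centred at $0$ that contains their supports. Let $\rho^n$ be the uniform probability measure on $\{0\}\times[n,2n]\subset\partial H$. Put $N_n:=h(\rho_D-\rho^n)$ and $\nu_n:=e^{N_n}M_D$. Up to a deterministic factor, $\nu_n$ is the chaos of the GFF normalized to have $\rho^n$-average zero. This normalization involves only the trace on $\partial H$. So, as in Remark~\ref{rem:markov}, the matrix $\E[e^{-\lambda\nu_n(f_j+f_l\circ\theta)}]$ is positive semidefinite for every $\lambda>0$. Since $x^\alpha$ is a positive multiple of $\int_0^\infty(1-e^{-\lambda x})\lambda^{-1-\alpha}\dd\lambda$, the matrix $\E[\nu_n(f_j+f_l\circ\theta)^\alpha]$ is conditionally negative semidefinite. By the Cameron--Martin theorem,
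\[
\frac{\E[\nu_n(f)^\alpha]}{\E[e^{\alpha N_n}]}=\E[M_D(e^{\alpha g_n}f)^\alpha],\qquad g_n(x):=\Cov(N_n,h_D(x))=O(1/n)\ \text{ uniformly on }D.
\]
Letting $n\to\infty$ shows that $\Psi(f_j+f_l\circ\theta)$ is conditionally negative semidefinite. By Schoenberg's theorem, $e^{-\Psi(f_j+f_l\circ\theta)}$ is positive semidefinite. This is the inequality in (A3) for linear combinations of the variables $e^{-\mu(f_j)}$. Such combinations are dense among square integrable functions of $\mu|_H$, and (A3) follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ARV13} R. Allez, R. Rhodes and V. Vargas. Lognormal $\star$-scale invariant random measures. \emph{Probab. Theory Related Fields} 155, 2013.
\bibitem{AP22} J. Aru and E. Powell. A characterisation of the continuum Gaussian free field in $d\geq2$ dimensions. arXiv:2103.07273.
\bibitem{APS19} J. Aru, E. Powell and A. Sep\'ulveda. Critical Liouville measure as a limit of subcritical measures. \emph{Electron. Commun. Probab.} 24, 2019.
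\bibitem{BM03} E. Bacry and J.-F. Muzy. Log-infinitely divisible multifractal processes. \emph{Comm. Math. Phys.} 236, 2003.
\bibitem{BJRV13} J. Barral, X. Jin, R. Rhodes and V. Vargas. Gaussian multiplicative chaos and KPZ duality. \emph{Comm. Math. Phys.} 323, 2013.
\bibitem{BaMa02} J. Barral and B. Mandelbrot. Multifractal products of cylindrical pulses. \emph{Probab. Theory Related Fields} 124, 2002.
\bibitem{BP24} N. Berestycki and E. Powell. \emph{Gaussian free field and Liouville quantum gravity}. arXiv:2404.16642.
\bibitem{BPR20} N. Berestycki, E. Powell and G. Ray. A characterisation of the Gaussian free field. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{BSS23} N. Berestycki, S. Sheffield and X. Sun. Equivalence of Liouville measure and Gaussian free field. arXiv:1410.5407.
\bibitem{Bi99} P. Billingsley. \emph{Convergence of probability measures}. Second edition, Wiley, 1999.
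\bibitem{BL20} M. Biskup and O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375, 2020.
\bibitem{BWZ17} R. Bondesan, D. Wieczorek and M. R. Zirnbauer. Gaussian free fields at the integer quantum Hall plateau transition. arXiv:1612.04109.
\bibitem{DKLM26} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$. arXiv:2603.06268.
\bibitem{DRSV14} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330, 2014.
\bibitem{DS11} B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.
\bibitem{Fu08} H. Furstenberg. Ergodic fractal measures and dimension conservation. \emph{Ergodic Theory Dynam. Systems} 28, 2008.
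\bibitem{GJ87} J. Glimm and A. Jaffe. \emph{Quantum physics: a functional integral point of view}. Second edition, Springer, 1987.
\bibitem{HH80} P. Hall and C. C. Heyde. \emph{Martingale limit theory and its application}. Academic Press, 1980.
\bibitem{Ja97} S. Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.
\bibitem{Ka85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.
\bibitem{KP76} J.-P. Kahane and J. Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22, 1976.
\bibitem{Ko62} A. N. Kolmogorov. A refinement of previous hypotheses concerning the local structure of turbulence in a viscous incompressible fluid at high Reynolds number. \emph{J. Fluid Mech.} 13, 1962.
\bibitem{Lu70} E. Lukacs. \emph{Characteristic functions}. Second edition, Griffin, 1970.
\bibitem{OA26} OpenAI. The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data. Preprint, github.com/openai/math, 2026.
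\bibitem{OS73} K. Osterwalder and R. Schrader. Axioms for Euclidean Green's functions. \emph{Comm. Math. Phys.} 31, 1973.
\bibitem{PG23} J. Padayasi and I. Gruzberg. Conformal invariance and multifractality at Anderson transitions in arbitrary dimensions. arXiv:2306.07340.
\bibitem{Po69} K. Pohlmeyer. The Jost--Schroer theorem for zero-mass fields. \emph{Comm. Math. Phys.} 12, 1969.
\bibitem{Pow21} E. Powell. Critical Gaussian multiplicative chaos: a review. arXiv:2006.13767.
\bibitem{RSV14} R. Rhodes, J. Sohier and V. Vargas. L\'evy multiplicative chaos and star scale invariant random measures. \emph{Ann. Probab.} 42, 2014.
\bibitem{RV14} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem{Sh16} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.
\bibitem{Vi24} S. Vihko. Reconstruction of log-correlated fields from multiplicative chaos measures. arXiv:2408.17219.
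\end{thebibliography}

\end{document}
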